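# Multiplicity one for the pair (Sp(2p+2q), Sp(2p) × Sp(2q))

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-Archimedean local field of characteristic different from 2. We prove that an irreducible representation of $\mathrm{Sp}_{2p+2q}(F)$ has, up to scalars, at most one linear form invariant under $\mathrm{Sp}_{2p}(F)\times \mathrm{Sp}_{2q}(F)$. The main step is to show that bi-symplectic-invariant distributions on square matrices are invariant under transposition. We prove this by adapting Mínguez's proof of Howe duality for dual pairs of type II. A separate, shorter argument treats $F=\mathbb R$.

## 1. Introduction

Let $F$ be a local field with $\operatorname{char}F\ne2$. For $m$ even, $\mathrm{Sp}_m$ is the symplectic group over $F$ of $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Put
$$G=\mathrm{Sp}_{2p+2q},\qquad H=\mathrm{Sp}_{2p}\times \mathrm{Sp}_{2q}.$$
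Representations are complex and smooth. Over $\mathbb R$ they are Casselman–Wallach representations, linear forms are continuous, and distributions are Schwartz distributions.

**Theorem A.** *Let $F$ be non-Archimedean or $\mathbb R$. Every bi-$H$-invariant distribution on $G$ is invariant under $g\mapsto g^{-1}$. For every irreducible representation $\pi$ of $G$,*
$$\dim \operatorname{Hom}_H(\pi,\mathbb C)\le 1 .$$
*If $F$ is non-Archimedean and this space is nonzero, then $\pi\simeq\pi^\vee$.*

**Theorem B.** *Let $F$ be non-Archimedean or $\mathbb R$, and let $m$ be even. Every distribution on the matrix space $M_m(F)$ that is invariant under left and right multiplication by $\mathrm{Sp}_m$ is invariant under transposition.*

### Previous results

Over non-Archimedean fields, multiplicity one was proved for $(\mathrm{GL}_{2n},\mathrm{Sp}_{2n})$ by Heumos and Rallis [HR], and for $(\mathrm{GL}_{p+q},\mathrm{GL}_p\times \mathrm{GL}_q)$ by Jacquet and Rallis [JR]. Li, Lu and Xiao [LLX] recently extended the latter to all characters.

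Aizenbud and Gourevitch [AG1] reduced questions of this kind to a property of the tangent space called regularity, and conjectured that every symmetric pair is regular. Regularity is known for the orthogonal and unitary analogues of $(G,H)$ [AG2] and for the "nice" pairs [Ai]. These results do not cover the family $(\mathrm{Sp}_{4r},\mathrm{Sp}_{2r}\times \mathrm{Sp}_{2r})$, which is one of the unresolved cases isolated by Rubio [Ru, Proposition 6.3]. Pairs of rank one were studied in [vD, BvD].

In 2026, Li, Xiao and Yu [LXY] and Ge [Ge] proved the regularity conjecture over $\mathbb C$, which gives multiplicity one for $(G,H)$ over $\mathbb C$. To my knowledge, that was the only local field over which it was known for general $p,q$.

Theorem A settles all remaining local fields of characteristic different from 2. In characteristic zero, Theorem B also gives the regularity of $(G,H)$. Indeed, an admissible element in the sense of [AG1] either lies in $H$, or $p=q$ and it acts on the tangent space $M_{2p}(F)$ by transposition, up to $H$.

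### The method

On invertible matrices, Theorem B holds orbit by orbit [HR]. On singular matrices it does not. For example, when $m=4$, transposition does not preserve the set of rank-two matrices with isotropic column space and nondegenerate row space.

We instead regard $C_c^\infty(M_m(F))$ as the Weil representation of $(\mathrm{GL}_m,\mathrm{GL}_m)$ and use the key idea of Mínguez [Mi]. This representation has two filtrations: the rank filtration, and Kudla's filtration [Ku] of its Jacquet modules. Each has a main term built from a regular representation. The other terms involve exceptional exponents, which are negative for the first filtration and positive for the second. If one extracts as much as possible of the Jacquet module along negative exponents, only the two main terms survive.

Mínguez applies this to irreducible quotients, one cuspidal representation at a time. We apply it to arbitrary quotients of finite length, using all negative exponents at once and keeping track of transposition (§4). The Offen–Sayag theorem on Klyachko models then gives Theorem B (§5), and descent gives Theorem A (§6). The real case (§7) uses instead a real version of the Gaussian argument of [LXY].

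## 2. Notation and quoted results

Until §7, $F$ is non-Archimedean. Write $G_m=\mathrm{GL}_m(F)$, $\nu=|\det|$ and $\mathcal S(X)=C_c^\infty(X)$. We write $\nu_l$ for $\nu$ on $G_l$.

Let $P_{t,k}$ be the upper block triangular parabolic subgroup of $G_{t+k}$ and $\bar P_{t,k}$ its opposite. Parabolic induction $\times$ and the Jacquet functor $r_{t,k}$ are normalized. A *constituent* is an irreducible subquotient.

We use the following standard facts [BZ1, BZ2, Re]:

* the geometric lemma;
* the isomorphism $\tau(g^{-\mathsf T})\simeq\tau^\vee$ for irreducible $\tau$;
* the theory of the Bernstein centre, including the decomposition of a finite-length representation as a direct sum according to cuspidal support;
* second adjointness, $\operatorname{Hom}(\operatorname{Ind}_{\bar P_{t,k}}V,\pi)=\operatorname{Hom}(V,r_{t,k}\pi)$.

### Prefixes

Let $\pi$ be a finite-length representation of $G_m$. If $\tau\otimes\sigma$ is a constituent of $r_{t,k}\pi$, we call $\tau$ a *left factor* and $\sigma$ a *right factor* of $\pi$. Since $V\times\tau\simeq\operatorname{Ind}_{\bar P}(\tau\otimes V)$, second adjointness gives:

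**(2.1)** *If $\pi,\tau$ are irreducible and $\pi$ is a quotient of $V\times\tau$ for some smooth $V$, then $\tau$ is a left factor of $\pi$.*

A sequence $(x_1,\dots,x_l)$ of real numbers is a *prefix* of $\pi$ if $r_{1,\dots,1,m-l}\pi$ has a constituent $\nu^{x_1}\otimes\dots\otimes\nu^{x_l}\otimes\sigma$. The empty prefix is allowed. A prefix of length $m$ is a *word*. For example, $\nu_l^{c}$ has the single word $(c-\frac{l-1}2,\dots,c+\frac{l-1}2)$.

An initial part of a prefix is a prefix. If $\tau\otimes\sigma$ is a constituent of $r_{t,k}\pi$, then a word of $\tau$ followed by a prefix of $\sigma$ is a prefix of $\pi$.

Call a prefix *negative* if all its letters lie in $\{-\frac12,-\frac32,\dots\}$. Its *weight* is the number of letters equal to $-\frac12$.

### Symmetric modules

A *symmetric $\Gamma$-module* is a smooth representation $V$ of $\Gamma\times\Gamma$ with a linear involution $\iota$ such that $\iota\circ(g,h)=(h,g)\circ\iota$. We call the two copies of $\Gamma$ the first and second *variables*.

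For a symmetric $\mathrm{Sp}_m$-module $V$, let $\mathcal O(V)$ be the $(-1)$-eigenspace of $\iota$ on the coinvariants $V_{\mathrm{Sp}_m\times \mathrm{Sp}_m}$. The functor $\mathcal O$ is right exact.

Let $\Omega_m=\mathcal S(M_m(F))$ be the symmetric $G_m$-module given by
$$((g,h)\Phi)(y)=\nu(gh)^{m/2}\Phi(g^{\mathsf T}yh),\qquad (\iota\Phi)(y)=\Phi(y^{\mathsf T}).$$
Theorem B says that $\mathcal O(\Omega_m)=0$.

Let $R_m=\mathcal S(G_m)\subset\Omega_m$. Multiplying functions by a power of $\nu$ shows that twisting by $\nu^c\boxtimes\nu^c$ does not change the symmetric module $R_m$. For irreducible $\tau$, the maximal $\tau$-isotypic quotient of $R_m$ in the first variable is $\tau\boxtimes\tau$.

### Three quoted theorems

**(Z)** [Ze, Theorem 6.1]. Let $\tau$ be irreducible, with cuspidal support consisting of characters $\nu^x$, $x\in\frac12+\mathbb Z$. There is a multiset of segments $\Delta_i=(b_i,b_i+1,\dots,e_i)$ such that
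$$\tau\hookrightarrow Z(\Delta_1)\times\dots\times Z(\Delta_s)$$
for every ordering with $e_1\ge\dots\ge e_s$. Here $Z(\Delta)$ is the character with word $\Delta$. In particular, the concatenation $\Delta_1\cdots\Delta_s$ is a word of $\tau$. Also, $\nu^x\times\dots\times\nu^x$ is irreducible and generic.

**(OS)** [OS, Proposition 1]. Let $U_a\subset G_a$ be the upper unitriangular group, with a nondegenerate character $\psi$. For $m-a$ even, let
$$\mathrm{Kl}_a=\left\{\begin{pmatrix}u&*\\0&h\end{pmatrix}:u\in U_a,\ h\in \mathrm{Sp}_{m-a}\right\},$$
with the character $\psi(u)$. The twisted coinvariants of $R_m$ under $\mathrm{Kl}_a\times \mathrm{Kl}_{a'}$ vanish if $a\ne a'$. If $a=a'$, then $\iota$ acts trivially on them.

The same holds for the groups $\begin{pmatrix}h&*\\0&u\end{pmatrix}$. To see this, apply $g\mapsto wg^{-\mathsf T}w$, where $w$ is the antidiagonal permutation matrix; this automorphism commutes with transposition. The choices of $\psi$ and of the symplectic form are immaterial, since changing them conjugates both variables by the same element.

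**(AAG)** [AAG, Theorem A and the paragraph following it]. Let $(\Gamma,L)$ be a symmetric pair over $F$ and $K\subset\Gamma$ a compact open subgroup. Then $\mathcal S(L\backslash\Gamma)^K$ is finitely generated over the Hecke algebra $\mathcal H(\Gamma,K)$.

## 3. The two filtrations

The next two lemmas are the filtrations of [Mi, §§2–3]. We prove them in our normalization because we need their compatibility with $\iota$.

**Lemma 3.1.** *The module $\Omega_m$ has a symmetric submodule $R'_m\simeq R_m$ such that $\Omega_m/R'_m$ has a filtration with quotients*
$$\operatorname{Ind}_{P_{m-l,l}\times P_{m-l,l}}^{G_m\times G_m}\big(R_{m-l}\otimes(\nu_l^{-l/2}\boxtimes\nu_l^{-l/2})\big),\qquad 1\le l\le m .$$
*Every irreducible quotient of $\Omega_m/R'_m$ in the first variable has a negative prefix of weight one.*

*Proof.* The Fourier transform for the pairing $\operatorname{tr}(xy^{\mathsf T})$ commutes with $\iota$. It identifies $\Omega_m$ with $\mathcal S(M_m(F))$ carrying the action
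$$\Phi(x)\mapsto\nu(gh)^{-m/2}\Phi(g^{-1}xh^{-\mathsf T}).$$
In this model let $R'_m=\mathcal S(G_m)$. The map $\Phi\mapsto\nu(y)^{-m}\Phi(y^{-\mathsf T})$ is a symmetric isomorphism $R'_m\to R_m$.

The matrices of rank $m-l$ fibre over their column and row spaces, with fibre $\{\operatorname{diag}(A,0):A\in G_{m-l}\}$. The unipotent radical of $P_{m-l,l}$ and the factor $G_l$ fix this fibre pointwise. So the normalized inducing character on $G_l$ is $\nu^{-m/2}\nu^{(m-l)/2}=\nu^{-l/2}$. Its word is $(\frac12-l,\dots,-\frac12)$, and the last assertion follows from (2.1). ∎

Now write $m=t+k$ and $P=P_{t,k}=MU$, with $M=G_t\times G_k$. Let $r^{(1)}$ and $r^{(2)}$ denote $r_{t,k}$ in the first and second variables. Define open sets $Y^\circ\subset Y\subset M_m(F)$ as follows:

* $Y$ consists of the matrices whose first $t$ rows are linearly independent;
* $Y^\circ$ consists of those whose upper left $t\times t$ block is invertible.

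**Lemma 3.2.**

1. *Every irreducible $G_t$-subquotient of $r^{(1)}(\Omega_m/\mathcal S(Y))$ has $\nu^{1/2}$ in its cuspidal support.*
2. *As a representation of $M\times G_m$, we have $r^{(1)}\mathcal S(Y)\simeq\operatorname{Ind}_{\bar P}^{G_m}(R_t\otimes\Omega_k)$, with induction in the second variable. The subspace $r^{(1)}\mathcal S(Y^\circ)$ corresponds to the functions supported in the open cell $\bar PP$.*
3. *As a symmetric $M$-module, $r^{(2)}r^{(1)}\mathcal S(Y^\circ)\simeq R_t\otimes\Omega_k$.*

*Proof.* (1) Consider the stratum where the first $t$ rows have rank $t-l$, with $l\geq1$. Sending a matrix to the space of linear relations among these rows is a $U$-invariant, $G_t$-equivariant map to $G_t/P_{l,t-l}$. On the fibre over the base point, the first $l$ rows vanish. Hence $G_l$ and the unipotent radical of $P_{l,t-l}$ fix this fibre pointwise.

The contribution of the stratum is therefore a $G_t$-module of the form $\nu_l^{c}\times V$, where
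$$c=\frac m2-\frac k2-\frac{t-l}2=\frac l2 .$$
The three terms come from the action on $\Omega_m$, the normalization of $r_{t,k}$, and the normalization of induction. The word of $\nu_l^{l/2}$ is $(\frac12,\dots,l-\frac12)$.

(2) The span of the first $t$ rows fibres $Y$ over $\bar P\backslash G_m$. The fibre consists of the matrices $\begin{pmatrix}A&0\\C&D\end{pmatrix}$ with $A\in G_t$. In the first variable, $U$ fixes $A$ and $D$ and acts simply transitively on $C$. So the isomorphism is $\Phi\mapsto f_\Phi$, where
$$f_\Phi(h)(A,D)=\int((1,h)\Phi)\begin{pmatrix}A&0\\C&D\end{pmatrix}dC .$$
To check the normalization, take $\operatorname{diag}(a,d)\in M$. In the first and second variables it contributes, respectively,
$$\nu(a)^{m/2}\nu(d)^{m/2-t}=\delta_P^{1/2}\,\nu(a)^{t/2}\nu(d)^{k/2},$$
$$\nu(a)^{m/2-k}\nu(d)^{m/2}=\delta_{\bar P}^{1/2}\,\nu(a)^{t/2}\nu(d)^{k/2}.$$
The preimage of the open cell is $Y^\circ$.

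(3) Each element of $Y^\circ$ is uniquely of the form $u^{\mathsf T}\operatorname{diag}(A,D)u'$, with $u,u'\in U$, $A\in G_t$ and $D\in M_k(F)$. The isomorphism is
$$\Phi\longmapsto \nu(A)^k\iint\Phi\big(u^{\mathsf T}\operatorname{diag}(A,D)u'\big)\,du\,du' ,$$
and it commutes with $\iota$. ∎

## 4. An extremal Jacquet module

Call an irreducible representation $\tau\otimes\sigma$ of $M=G_t\times G_k$ *extremal* if it satisfies the following two conditions.

* **(E1)** The cuspidal support of $\tau$ consists of characters among $\nu^{-1/2},\nu^{-3/2},\dots$. If $t>0$, every word of $\tau$ ends in $-\frac12$.
* **(E2)** The representation $\sigma$ has no negative prefix of positive weight.

Condition (E1) passes to right factors of $\tau$.

**Proposition 4.1.** *Let $\Pi\neq0$ be a symmetric quotient of $\Omega_m$ of finite length. Then there are a decomposition $m=t+k$ and a nonzero symmetric direct summand $N$ of $r^{(2)}r^{(1)}\Pi$ such that:*

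1. *all constituents of $N$, in either variable, are extremal;*
2. *$N$ is a quotient of $R_t\otimes R_k$ as a symmetric $M$-module.*

*Proof.* By a prefix of $\Pi$ we mean a prefix of one of its constituents in the first variable. Because of $\iota$, the second variable gives the same prefixes.

Among the negative prefixes of $\Pi$ of maximal weight, choose one of minimal length $t$. Let $\alpha$ be the corresponding cuspidal support for $G_t$. Let $\Pi_\alpha\ne0$ be the summand of $r^{(1)}\Pi$ on which $G_t$ has cuspidal support $\alpha$. Let $N$ be the summand of $r^{(2)}r^{(1)}\Pi$ on which both copies of $G_t$ have cuspidal support $\alpha$. The projection onto $N$ commutes with $\iota$.

*Step 1: the constituents are extremal.* Let $\tau\otimes\sigma$ occur in $N$ in either variable. Every word of $\tau$ is a negative prefix of $\Pi$ of maximal weight. If it did not end in $-\frac12$, deleting its last letter would contradict the minimality of $t$. This proves (E1). A negative prefix of $\sigma$ of positive weight, appended to a word of $\tau$, would contradict the maximality of the weight. This proves (E2).

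*Step 2: $N\neq0$.* Since $\nu^{1/2}\notin\alpha$, Lemma 3.2(1) shows that $r^{(1)}\mathcal S(Y)$ surjects onto $\Pi_\alpha$. By Lemma 3.2(2) we get a surjection
$$\operatorname{Ind}_{\bar P}^{G_m}(R_t\otimes\Omega_k)\twoheadrightarrow\Pi_\alpha. \tag{4.1}$$
Second adjointness gives a nonzero map $R_t\otimes\Omega_k\to r^{(2)}\Pi_\alpha$. Its image has finite length, so it has an irreducible quotient. The $G_t\times G_t$-component of this quotient is a quotient of $R_t$, hence of the form $\tau\boxtimes\tau$. Its first factor has support $\alpha$, so both do. Thus $N\ne0$.

*Step 3: the open cell surjects onto $N$.* Apply $r^{(2)}$ to (4.1) and project onto $N$. By the geometric lemma, the source has a filtration with pieces
$$\mathcal F_l(R_t\otimes\Omega_k),\qquad 0\le l\le\min(t,k).$$
Here $\mathcal F_l$ is the following functor in the second variable. It applies $r_{t-l,l}\otimes r_{l,k-l}$, and then induces according to the rule
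$$(\tau_1\otimes\tau_2)\otimes(V_1\otimes V_2)\longmapsto(V_1\times\tau_1)\otimes(V_2\times\tau_2).$$
The piece $l=0$ is the submodule $r^{(2)}r^{(1)}\mathcal S(Y^\circ)$.

Suppose this piece does not surject onto $N$. Take an irreducible quotient $(\tau\otimes\sigma)\boxtimes(\tau'\otimes\sigma')$ of the cokernel. It receives a nonzero map from $\mathcal F_l(R_t\otimes\Omega_k)$ for some $l\ge1$.

The functor $\mathcal F_l$ is exact and commutes with direct sums. It therefore commutes with taking the maximal $\tau$-isotypic quotient in the first variable, and we may replace $R_t$ by $\tau\boxtimes\tau$. Restricting to $G_k$ in the second variable, we find that $\sigma'$ is a quotient of some $V'\times\tau_2$, where $\tau_2$ is a right factor of $\tau$ of size $l$.

By (2.1), $\tau_2$ is a left factor of $\sigma'$. By (E1), a word of $\tau_2$ is negative and has positive weight. This contradicts (E2) for $\sigma'$.

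Lemma 3.2(3) now gives a symmetric surjection $R_t\otimes\Omega_k\to N$.

*Step 4: the boundary does not contribute.* The cokernel of $R_t\otimes R'_k\to N$ is a quotient of $R_t\otimes(\Omega_k/R'_k)$. By Lemma 3.1, an irreducible quotient of this cokernel would violate (E2). So the cokernel is zero. Since $R'_k\simeq R_k$, this proves (2). ∎

## 5. Proof of Theorem B for non-Archimedean fields

Let $m=t+k$ be even. In this section $a$ runs over the integers with $0\le a\le\min(t,k)$ and $a\equiv k \pmod 2$. For a smooth $M$-module $V$, put
$$J_a(V)=(r_{t-a,a}\otimes r_{a,k-a})V,$$
a representation of $G_{t-a}\times G_a\times G_a\times G_{k-a}$. We define two quotients of it. In both, $h_1\in \mathrm{Sp}_{t-a}$ and $h_2\in \mathrm{Sp}_{k-a}$.

* $C_a(V)$ is the largest quotient on which each $(h_1,g^{-\mathsf T},g,h_2)$, with $g\in G_a$, acts by $\nu(g)$.
* $K_a(V)$ is the largest quotient on which each $(h_1,u,u',h_2)$, with $u,u'\in U_a$, acts by $\psi(u)\psi(u')$.

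Thus $K_a$ takes Klyachko coinvariants for both $G_t$ and $G_k$. The next lemma is a standard orbit computation, of the kind used in [HR].

**Lemma 5.1.** *The $\mathrm{Sp}_m$-orbits on $G_m/\bar P$ are indexed by the integers $a$, and the union of those with $a\le j$ is open. The subquotient of $\operatorname{Ind}_{\bar P}^{G_m}V$ attached to the orbit $a$ has $\mathrm{Sp}_m$-coinvariants $C_a(V)$, naturally in $V$.*

*Proof.* Identify $G_m/\bar P$ with the set of $k$-dimensional subspaces $E\subset F^m$. The factor $G_k$ acts on $E$ and $G_t$ acts on $F^m/E$. By Witt's theorem, the orbit of $E$ is determined by the dimension $a$ of its radical $E_0$, which is upper semicontinuous.

The stabilizer $Q$ of $E$ in $\mathrm{Sp}_m$ has Levi factor $\mathrm{Sp}_{t-a}\times G_a\times \mathrm{Sp}_{k-a}$. Its unipotent radical is that of the stabilizer of $E_0$. In suitable bases, the image of $Q$ in $M$ consists of all pairs
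$$\left(\begin{pmatrix}h_1&*\\0&g^{-\mathsf T}\end{pmatrix},\begin{pmatrix}g&*\\0&h_2\end{pmatrix}\right).$$

Integration over the orbit identifies the required coinvariants with $(V\otimes\delta_{\bar P}^{1/2}\delta_Q^{-1})_Q$. On $G_a$ we have $\delta_Q=\nu^{m-a+1}$ and $\delta_{\bar P}^{1/2}=\nu^{m/2}$. The unnormalized Jacquet module is $J_a(V)$ twisted by $\nu^{(m-2a)/2}$. The total exponent is
$$\tfrac m2+\tfrac{m-2a}2-(m-a+1)=-1,$$
which gives $C_a(V)$. ∎

Let $\mathcal B$ be the category of $M$-modules that are unions of finite-length submodules all of whose constituents are extremal.

**Lemma 5.2.** *On $\mathcal B$ there is a natural surjection $K_a\to C_a$.*

*Proof.* Put $\Gamma=G_a\times G_a$ and
$$\omega=(\nu^{-1/2}\times\dots\times\nu^{-1/2})\boxtimes(\nu^{1/2}\times\dots\times\nu^{1/2}).$$
This representation is irreducible and generic, and no other irreducible representation has its cuspidal support. Hence there is a natural decomposition $J_a(V)=J^0\oplus J^1$, in which all $\Gamma$-constituents of $J^0$ equal $\omega$ and none of those of $J^1$ do.

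*The summand $J^1$ does not contribute to $C_a(V)$.* By right exactness it suffices to check this on constituents. Suppose that a constituent $\tau_1\otimes\tau_2\otimes\sigma_1\otimes\sigma_2$ of $J_a(\tau\otimes\sigma)$ contributes, with $\tau\otimes\sigma$ extremal. Then $\sigma_1\simeq\nu\tau_2$.

Apply (Z) to $\tau_2$. By (E1), the last segment ends in $-\frac12$. Since its endpoint is the smallest, all the segments end in $-\frac12$, and any of them may be placed first.

Suppose one segment begins at $b\le-\frac32$. Then $(b,\dots,-\frac32)$ is a prefix of $\tau_2$. So $(b+1,\dots,-\frac12)$ is a prefix of $\sigma_1$, hence of $\sigma$, contrary to (E2). Thus every segment is $(-\frac12)$, and $\tau_2\boxtimes\sigma_1=\omega$.

*The summand $J^0$.* Let $\Delta=\{(g^{-\mathsf T},g)\}\subset\Gamma$, with the character $\nu(g)$. Let $\mathcal A$ be the category of unions of finite-length $\Gamma$-modules all of whose constituents are $\omega$. We construct a natural surjection of twisted coinvariants
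$$X_{U_a\times U_a,\,\psi\boxtimes\psi}\twoheadrightarrow X_{\Delta,\nu}\qquad(X\in\mathcal A). \tag{5.1}$$

Let $\mathcal E$ be the largest submodule of the unnormalized smooth induction $\operatorname{Ind}_\Delta^\Gamma\nu$ that lies in $\mathcal A$. For $X\in\mathcal A$ we have $\operatorname{Hom}_\Delta(X,\nu)=\operatorname{Hom}_\Gamma(X,\mathcal E)$. By Schur's lemma this space is one-dimensional for $X=\omega$. So $\mathcal E$ has a unique irreducible submodule, which is isomorphic to $\omega$ and lies in every nonzero submodule.

The Whittaker coinvariant functor is exact. Hence a nonzero Whittaker functional on $\omega$ extends to a Whittaker functional $\lambda$ on $\mathcal E$. The map $\varphi\mapsto\lambda\circ\varphi$ is then a natural injection
$$\operatorname{Hom}_\Gamma(X,\mathcal E)\hookrightarrow\operatorname{Hom}_{U_a\times U_a}(X,\psi\boxtimes\psi).$$
For $X$ of finite length these spaces are finite-dimensional, and dualizing gives (5.1). The general case follows by taking direct limits.

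Finally, project $J_a(V)$ onto $J^0$, apply (5.1), and take coinvariants under $\mathrm{Sp}_{t-a}\times \mathrm{Sp}_{k-a}$. ∎

**Proposition 5.3.** *If $N$ is as in Proposition 4.1, then $\mathcal O\big(\operatorname{Ind}_{\bar P\times\bar P}^{G_m\times G_m}N\big)=0$.*

*Proof.* In each variable, $N$ belongs to $\mathcal B$. Proposition 4.1(2) and Lemma 5.2 give surjections
$$K_a^{(1)}K_{a'}^{(2)}(R_t\otimes R_k)\twoheadrightarrow K_a^{(1)}K_{a'}^{(2)}N\twoheadrightarrow C_a^{(1)}C_{a'}^{(2)}N .$$
By naturality, the second map does not depend on the order in which the two variables are treated. Hence both maps commute with $\iota$ when $a=a'$.

The space on the left is the tensor product of the spaces in (OS) for $R_t$ and $R_k$. It vanishes if $a\neq a'$, and $\iota$ acts trivially on it if $a=a'$. The same therefore holds for the space on the right.

Filter the induced module by the $\iota$-stable open sets $\{a+a'\le j\}$. By Lemma 5.1, the coinvariants of the $j$-th graded piece are
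$$\bigoplus_{a+a'=j}C_a^{(1)}C_{a'}^{(2)}N.$$
On a diagonal orbit, take a base point $(E,E)$ and the same measure in both variables. Then the involution induced on $C_a^{(1)}C_a^{(2)}N$ is the one coming from $N$. So $\mathcal O$ vanishes on each graded piece, and right exactness finishes the proof. ∎

**Lemma 5.4.** *If $\mathcal O(\Omega_m)\ne0$, then $\mathcal O(\Pi)\neq0$ for some symmetric quotient $\Pi$ of $\Omega_m$ of finite length.*

*Proof.* Put $\Gamma=G_m\times G_m$ and $L=\mathrm{Sp}_m\times \mathrm{Sp}_m$. Choose a finite set $\mathfrak s$ of Bernstein components of $\Gamma$, stable under exchange of the variables, such that $\mathcal O(\Omega_m^{\mathfrak s})\ne0$. Let $\mathfrak Z$ be the centre attached to $\mathfrak s$, and let $\mathfrak Z^+$ be its subalgebra fixed by the exchange. Then $\mathfrak Z^+$ is a finitely generated $\mathbb C$-algebra, and $\mathfrak Z$ is finite over it.

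Each Bernstein component of each $R_j$ is finitely generated. Parabolic induction preserves finite generation, and only finitely many components of a Levi subgroup induce into $\mathfrak s$. By Lemma 3.1, $\Omega_m^{\mathfrak s}$ is therefore finitely generated.

It is thus a quotient of finitely many copies of $\mathcal S(\Gamma/K)^{\mathfrak s}$, for some compact open $K$. Now $\mathcal S(\Gamma/K)_L\simeq\mathcal S(L\backslash\Gamma)^K$, and $\mathcal H(\Gamma,K)$ is finite over the Bernstein centre. By (AAG), $(\Omega_m^{\mathfrak s})_L$ is a finitely generated $\mathfrak Z^+$-module.

Its direct summand $\mathcal O(\Omega_m^{\mathfrak s})$ is nonzero and finitely generated, so it has nonzero reduction modulo some maximal ideal $\mathfrak m\subset\mathfrak Z^+$. Take $\Pi=\Omega_m^{\mathfrak s}/\mathfrak m\Omega_m^{\mathfrak s}$. This module is finitely generated and killed by an ideal of finite codimension in $\mathfrak Z$, so it has finite length. ∎

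**Proof of Theorem B.** Suppose $\mathcal O(\Omega_m)\neq0$. By Lemma 5.4, some symmetric quotient $\Pi$ of finite length carries a nonzero $\mathrm{Sp}_m\times \mathrm{Sp}_m$-invariant functional $T$ with $T\circ\iota=-T$. The largest $G_m\times G_m$-submodule contained in $\ker T$ is $\iota$-stable. Dividing by it, we may assume that $T$ vanishes on no nonzero submodule of $\Pi$.

Take $N$ as in Proposition 4.1. By second adjointness, the inclusion $N\subset r^{(2)}r^{(1)}\Pi$ gives a nonzero map
$$\varphi:\operatorname{Ind}_{\bar P\times\bar P}^{G_m\times G_m}N\to\Pi .$$
This map commutes with $\iota$, because it is obtained by applying the same natural adjunction map in each variable. By Proposition 5.3, $T\circ\varphi=0$. So $T$ vanishes on the nonzero submodule $\operatorname{im}\varphi$, a contradiction. ∎

## 6. Proof of Theorem A for non-Archimedean fields

Let $W$ be a symplectic space, and write $x^*$ for the adjoint of $x\in\operatorname{End}W$. An involution $\theta\in \mathrm{Sp}(W)$ is self-adjoint. Its conjugacy class is determined by the dimensions of its eigenspaces. For two involutions $\theta_1,\theta_2$, put
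$$\gamma=\theta_1\theta_2,\qquad A=\gamma+\gamma^{-1},\qquad D=\gamma-\gamma^{-1},\qquad S=\theta_1+\theta_2=\theta_1(1+\gamma).$$
The operator $A$ commutes with both $\theta_i$, and $D$ anticommutes with both. Moreover,
$$A^*=A,\quad D^*=-D,\quad S^*=S,\quad D^2=A^2-4,\quad S^2=A+2,$$
$$S\theta_1=\theta_2S,\qquad S\theta_2=\theta_1S .$$

The following lemma holds over any field of characteristic different from 2.

**Lemma 6.1.** *If $1+\gamma$ is invertible, then conjugation by some $g\in \mathrm{Sp}(W)$ exchanges $\theta_1$ and $\theta_2$.*

*Proof.* The generalized $1$-eigenspace of $\gamma$ and its orthogonal complement are nondegenerate and stable under both $\theta_i$. We treat them separately.

If $\gamma$ is unipotent, then so is $S^2/4$. The binomial series gives a polynomial $b$ in $A$ with $b^2S^2=1$. Take $g=Sb$.

Now suppose $D$ is invertible. Let $W^+$ be the $1$-eigenspace of $\theta_1$, so that $W=W^+\oplus DW^+$ is an orthogonal sum.

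We claim that $W^+=L_1\oplus L_2$ with $L_1,L_2$ Lagrangian and $A$-stable. Since $A$ is self-adjoint, each cyclic subspace $F[A]v$ is isotropic and the primary decomposition is orthogonal. On a primary component with minimal polynomial $f^e$, choose $v,w$ with $\langle f(A)^{e-1}v,w\rangle\ne0$. Then $F[A]v$ and $F[A]w$ are perfectly paired. Splitting off their sum and using induction proves the claim.

The spaces $\Lambda_i=L_i\oplus DL_i$ are complementary Lagrangians of $W$. They are stable under $\theta_1$, $A$ and $D$, hence under $\theta_2$. Take $g=Sb$, where $b=S^{-2}$ on $\Lambda_1$ and $b=1$ on $\Lambda_2$. ∎

Write $G=\mathrm{Sp}(W)$, and identify $X=G/H$ with a conjugacy class of involutions. Through the map $(g_1,g_2)\mapsto g_1^{-1}g_2$, bi-$H$-invariant distributions on $G$ correspond to $G$-invariant distributions on $X\times X$. Inversion corresponds to the swap $s(\theta_1,\theta_2)=(\theta_2,\theta_1)$.

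Call a distribution *odd* if it is invariant under the relevant symplectic group and negated by $s$. It suffices to show that there is no nonzero odd distribution on the space $\mathcal Z$ of all pairs of conjugate involutions in $\mathrm{Sp}(W)$.

**Reduction to two factors.** By Bernstein's localization principle [Be, §1.4], we may fix the characteristic polynomial of $\gamma$. The generalized $(-1)$-eigenspace $W_-$ of $\gamma$ then varies continuously, within a single $G$-orbit of nondegenerate subspaces. By Frobenius descent [Be, §1.5], we may fix $W_-$ and $W_0=W_-^\perp$. No modulus character appears, since all the groups involved are unimodular.

By Lemma 6.1, the two involutions are conjugate on $W_0$, and hence also on $W_-$. So the remaining space is a product $\mathcal Z_0\times\mathcal Z_-$ of spaces of pairs of conjugate involutions, acted on by $\mathrm{Sp}(W_0)\times \mathrm{Sp}(W_-)$. The coinvariants of $\mathcal S(\mathcal Z_0\times\mathcal Z_-)$ are the tensor product of the coinvariants of the two factors. It is therefore enough to show that neither factor carries a nonzero odd distribution.

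**The factor $\mathcal Z_0$.** By Lemma 6.1, $s$ preserves every $\mathrm{Sp}(W_0)$-orbit, so no orbit carries a nonzero odd distribution. For an algebraic action this implies that the whole space carries none [BZ1, §§6.9, 6.15].

**The factor $\mathcal Z_-$.** Here $u=-\gamma$ is unipotent. Define its roots by the binomial series, and put
$$\theta=\theta_1u^{1/2},\qquad \xi=(u-1)(u+1)^{-1}.$$
Then $\theta$ is a symplectic involution, and $\xi\in\mathfrak{sp}(W_-)$ is nilpotent and anticommutes with $\theta$. Conversely, such a pair $(\theta,\xi)$ determines
$$\theta_1=\theta u^{-1/2},\qquad\theta_2=-\theta u^{1/2}.$$
These are conjugate by $u^{\pm1/4}$ to $\theta$ and $-\theta$ respectively. So they are conjugate to each other exactly when the two eigenspaces of $\theta$ have the same dimension $m$. In these coordinates, $s(\theta,\xi)=(-\theta,-\xi)$.

Apply Frobenius descent for the group $\mathrm{Sp}(W_-)\times\langle s\rangle$ to fix $\theta=\operatorname{diag}(1,-1)$ on $W_-=F^m\oplus F^m$. Its stabilizer is generated by $\mathrm{Sp}_m\times \mathrm{Sp}_m$ and $(\kappa,s)$, where $\kappa$ exchanges the two summands. Write
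$$\xi=\begin{pmatrix}0&x\\-x^*&0\end{pmatrix}.$$
This identifies the fibre with a closed subset of $M_m(F)$, on which $\mathrm{Sp}_m\times \mathrm{Sp}_m$ acts by left and right multiplication. The element $(\kappa,s)$ acts by $\xi\mapsto-\kappa\xi\kappa$, that is, by
$$x\longmapsto x^*=J^{-1}x^{\mathsf T}J. \tag{6.1}$$
Since $J\in \mathrm{Sp}_m$, Theorem B shows that every odd distribution vanishes. This proves the first assertion of Theorem A.

**Multiplicity one.** The Gelfand–Kazhdan criterion ([Pr, Lemma 4.2], [AG1, Theorem 8.1.5]) now gives
$$\dim\operatorname{Hom}_H(\pi,\mathbb C)\cdot\dim\operatorname{Hom}_H(\pi^\vee,\mathbb C)\le1 .$$
By [MVW, Chapter 4, II.1], $\pi^\vee$ is the conjugate of $\pi$ by any similitude with multiplier $-1$. Such a similitude can be chosen to normalize $H$. So the two dimensions are equal, and each is at most one.

**Self-duality.** Suppose $\ell$ and $\ell'$ are nonzero invariant forms on $\pi$ and $\pi^\vee$. The distribution $f\mapsto\ell'(\ell\circ\pi(f))$ is nonzero and bi-$H$-invariant. It factors through the irreducible $G\times G$-quotient of $\mathcal S(G)$ attached to $\pi$. Being invariant under inversion, it also factors through the quotient attached to $\pi^\vee$. Hence $\pi\simeq\pi^\vee$. ∎

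## 7. The real case

The following lemma is the Gaussian argument of [LXY, §3], stated for real groups.

**Lemma 7.1.** *Let $V$ be a Euclidean space, and let $L\subset \mathrm{GL}(V)$ be a closed subgroup. Put $K=L\cap \mathrm O(V)$, and let $s$ be an orthogonal involution normalizing $L$. Let $I\subset\mathbb C[V]$ be the ideal generated by the forms $\mu_B(x)=\langle Bx,x\rangle$, for $B\in\operatorname{Lie}L$. If $s$ acts trivially on $\mathbb C[V]^K$ modulo $I$, then every $L$-invariant tempered distribution on $V$ is $s$-invariant.*

*Proof.* Let $T$ be $L$-invariant and negated by $s$, and put $\phi=e^{-|x|^2/2}$. We show by induction on the degree that $T(f\phi)=0$ for every polynomial $f$.

By averaging, we may assume that $f$ is $K$-invariant and negated by $s$. Then $f\in I$, so $f=\sum\mu_{B_j}f_j$ with $\deg f_j\le\deg f-2$. Let $\partial_B$ be the vector field $x\mapsto Bx$. Since $\partial_B\phi=-\mu_B\phi$, the invariance of $T$ and the induction hypothesis give
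$$T(f\phi)=\sum_j T\big((\partial_{B_j}f_j)\phi\big)=0.$$
The functions $f\phi$ are dense in the Schwartz space, so $T=0$. ∎

**Proof of Theorem B over $\mathbb R$.** Take $V=M_m(\mathbb R)$ with the action of $\mathrm{Sp}_m\times \mathrm{Sp}_m$, and let $s$ be transposition. Put
$$\eta=\begin{pmatrix}0&x\\x^{\mathsf T}&0\end{pmatrix},\qquad \mathbf J=\operatorname{diag}(J,J),\qquad \varepsilon=\operatorname{diag}(1,-1).$$
Write $\eta=\alpha+\beta$, where $\alpha$ commutes with $\mathbf J$ and $\beta$ anticommutes with it. Both matrices are symmetric and anticommute with $\varepsilon$.

The symmetric elements of $\mathfrak{sp}_m$ are the symmetric matrices anticommuting with $J$. Hence $I$ is generated by the entries of the part of $\eta^2$ that anticommutes with $\mathbf J$. This part is $\alpha\beta+\beta\alpha$.

By the first fundamental theorem for $\mathrm{GL}_{m/2}(\mathbb C)^2$, the invariants of $\mathrm U(m/2)^2$ are generated by traces of words in $\alpha,\beta,\mathbf J,\varepsilon$. Modulo $I$, they are therefore generated by
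$$\operatorname{tr}(\alpha^i\beta^j\mathbf J^k\varepsilon^l),\qquad k,l\in\{0,1\}.$$
Transposition of $x$ multiplies such a trace by $(-1)^l$. We check that the traces with $l=1$ vanish modulo $I$.

* If $j$ is odd, conjugation by $\mathbf J$ changes the sign of the trace.
* If $j$ is even and $i>0$, moving one $\alpha$ cyclically around the trace changes its sign.
* If $j$ is even, $i=0$ and $k=1$, the matrix is skew-symmetric.
* If $i=k=0$ and $j>0$, moving one $\beta$ cyclically changes the sign. Finally, $\operatorname{tr}\varepsilon=0$.

So Lemma 7.1 applies. ∎

We need one more linear statement; compare [AS].

**Lemma 7.2.** *A tempered distribution on $\{y\in M_m(\mathbb R):y^*=y\}$ that is invariant under conjugation by $\mathrm{Sp}_m$ is invariant under conjugation by all symplectic similitudes.*

*Proof.* It suffices to treat conjugation by an orthogonal involution that anticommutes with $J$. Write $y=\alpha+\beta$, where $\alpha$ commutes with $J$ and $\beta$ anticommutes with it. Then $\alpha^{\mathsf T}=\alpha$ and $\beta^{\mathsf T}=-\beta$. The ideal $I$ is generated by the entries of $[y,y^{\mathsf T}]=-2[\alpha,\beta]$.

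Modulo $I$, the $\mathrm U(m/2)$-invariants are generated by the traces $\operatorname{tr}(\alpha^i\beta^jJ^k)$ with $k\in\{0,1\}$. The involution multiplies such a trace by $(-1)^k$. For $k=1$ the trace vanishes modulo $I$: conjugate by $J$ if $j$ is odd, and transpose if $j$ is even. Now apply Lemma 7.1. ∎

**Proof of Theorem A over $\mathbb R$.** As in §6, we must show that $X\times X$ carries no nonzero odd distribution. We use generalized Harish-Chandra descent [AG1, §3.1] for the action of $G\times\langle s\rangle$. It says that it suffices to prove the corresponding vanishing on the normal space to each closed orbit, for the action of the stabilizer.

At a point $(\theta_1,\theta_2)$ with closed orbit, $\gamma$ is semisimple [AG1, §7.2]. The normal space is
$$\mathfrak n=\{\xi\in\mathfrak{sp}(W):\theta_i\xi=-\xi\theta_i\ \text{ for } i=1,2\},$$
embedded in the tangent space as $(\xi,-\xi)$. If $g$ exchanges $\theta_1$ and $\theta_2$, then $(g,s)$ acts on $\mathfrak n$ by $\xi\mapsto-g\xi g^{-1}$.

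Decompose $W$ according to the irreducible factors of the minimal polynomial of $A$. Both $\mathfrak n$ and the centralizer $C$ of $\theta_1,\theta_2$ in $G$ decompose accordingly. On each summand, it suffices to find $g$ such that $\xi\mapsto-g\xi g^{-1}$ fixes all $C$-invariant distributions. There are three cases.

* If $\gamma=1$, take $g=\theta_1$. The map is the identity.
* If $\gamma=-1$, the eigenspaces of $\theta_1$ have equal dimension, as in §6. Take $g=\kappa$. The map is (6.1), and Theorem B applies.
* Otherwise $D$ is invertible, and $E=\mathbb R[A]$ is $\mathbb R$ or $\mathbb C$. Restriction to $W^+$ identifies $C$ with $\mathrm{Sp}_E(W^+)$. Writing $\xi=Dy$ identifies $\mathfrak n$ with the self-adjoint $E$-linear operators $y$ on $W^+$. Take $g=Sb$ as in Lemma 6.1. Since $S$ anticommutes with $D$, the map is $y\mapsto byb^{-1}$, and $b$ is a similitude of $W^+$. If $E=\mathbb C$, then $b\in E^\times C$. If $E=\mathbb R$, Lemma 7.2 applies.

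This proves the assertion on distributions. Multiplicity one follows as in §6, because the Gelfand–Kazhdan criterion [AG1, Theorem 8.1.5] and the description of $\pi^\vee$ [Ad] both hold over $\mathbb R$. ∎

## References

[Ad] J. Adams, *The real Chevalley involution*, Compos. Math. 150 (2014).

[Ai] A. Aizenbud, *A partial analog of integrability theorem for distributions on p-adic spaces and applications*, arXiv:0811.2768.

[AAG] A. Aizenbud, N. Avni, D. Gourevitch, *Spherical pairs over close local fields*, Comment. Math. Helv. 87 (2012); arXiv:0910.3199.

[AG1] A. Aizenbud, D. Gourevitch, *Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet–Rallis's theorem*, Duke Math. J. 149 (2009); arXiv:0812.5063.

[AG2] A. Aizenbud, D. Gourevitch, *Some regular symmetric pairs*, arXiv:0805.2504.

[AS] A. Aizenbud, E. Sayag, *Invariant distributions on non-distinguished nilpotent orbits with application to the Gelfand property of (GL(2n,R), Sp(2n,R))*, arXiv:0810.1853.

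[Be] J. Bernstein, *P-invariant distributions on GL(N) and the classification of unitary representations of GL(N) (non-Archimedean case)*, Lecture Notes in Math. 1041 (1984).

[BZ1] J. Bernstein, A. Zelevinsky, *Representations of the group GL(n,F) where F is a non-Archimedean local field*, Russian Math. Surveys 31 (1976).

[BZ2] J. Bernstein, A. Zelevinsky, *Induced representations of reductive p-adic groups I*, Ann. Sci. ENS 10 (1977).

[BvD] E. Bosman, G. van Dijk, *A new class of Gelfand pairs*, Geom. Dedicata 50 (1994).

[vD] G. van Dijk, *On a class of generalized Gelfand pairs*, Math. Z. 193 (1986).

[Ge] Y. Ge, *Multiplicity one and van Dijk's conjecture for connected complex symmetric spaces*, arXiv:2610.14540.

[HR] M. Heumos, S. Rallis, *Symplectic-Whittaker models for Gl(n)*, Pacific J. Math. 146 (1990).

[JR] H. Jacquet, S. Rallis, *Uniqueness of linear periods*, Compositio Math. 102 (1996).

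[Ku] S. Kudla, *On the local theta-correspondence*, Invent. Math. 83 (1986).

[LLX] Y. Li, H. Lu, J. Xiao, *Uniqueness of twisted linear periods*, arXiv:2610.26983.

[LXY] Y. Li, J. Xiao, J. Yu, *Regularity of complex symmetric pairs*, arXiv:2608.18928.

[Mi] A. Mínguez, *Correspondance de Howe explicite: paires duales de type II*, Ann. Sci. ENS 41 (2008).

[MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291 (1987).

[OS] O. Offen, E. Sayag, *Uniqueness and disjointness of Klyachko models*, J. Funct. Anal. 254 (2008); arXiv:0711.2884.

[Pr] D. Prasad, *Trilinear forms for representations of GL(2) and local ε-factors*, Compositio Math. 75 (1990).

[Re] D. Renard, *Représentations des groupes réductifs p-adiques*, Cours Spécialisés 17, SMF (2010).

[Ru] R. Rubio, *On the Gelfand property for complex symmetric pairs*, arXiv:1905.11820.

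[Ze] A. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. ENS 13 (1980).
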